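# Almost logarithmic compression in nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eskenazis, Mendel and Naor proved that some metric space embeds coarsely into no Alexandrov space of nonpositive curvature. Their obstruction collapses the distance $R$ in graphs of degree $e^{\Theta(R^2)}$. We lower the degree to $e^{O((\log R)^2\log\log R)}$. We also construct a finitely generated group all of whose Lipschitz maps into such spaces have compression $O(\log t\log\log t)$. Finally, we extend coarse non-universality to uniformly convex metric spaces with an arbitrary modulus of convexity. The proofs use neither metric cotype nor martingales. We do not settle whether some space of bounded geometry admits no coarse embedding at all into nonpositive curvature.

## 1. Introduction

A complete metric space $(X,d)$ is an Alexandrov space of global nonpositive curvature, or a *Hadamard space*, if for all $x,y\in X$ there is $m\in X$ such that
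$$\forall z\in X,\qquad d(z,m)^2\le \tfrac12d(z,x)^2+\tfrac12d(z,y)^2-\tfrac14d(x,y)^2. \tag{1}$$
The *compression* of a map $f:Z\to X$ between metric spaces is
$$\omega_f(t)=\inf\{d(f(x),f(y)):\ d_Z(x,y)\ge t\}.$$
The map is a *coarse embedding* if $\omega_f(t)\to\infty$ and $d(f(x),f(y))\le\Omega(d_Z(x,y))$ for some nondecreasing $\Omega:[0,\infty)\to[0,\infty)$. If $Z$ is a connected graph, such a map is $\Omega(1)$-Lipschitz. We write $\lesssim$ for an inequality up to a constant factor, which is universal unless subscripts indicate otherwise.

Answering a question of Gromov [Gr], Eskenazis, Mendel and Naor [EMN] found a metric space that embeds coarsely into no Hadamard space. Their example does not have bounded geometry, and they asked whether a space of bounded geometry, or a finitely generated group, could play this role. We prove that the embeddings of such a space can be forced to be almost logarithmically poor.

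**Theorem 1.** *There is a finitely generated elementary amenable group $\Gamma$, with a word metric, such that every $1$-Lipschitz map $f$ from $\Gamma$ to any Hadamard space satisfies*
$$\forall t\ge16,\qquad \omega_f(t)\lesssim \log t\,\log\log t .$$

To our knowledge, no space of bounded geometry was previously known to have compression exponent below $1/2$ in all Hadamard spaces. If the degree may grow, the compression becomes bounded.

**Theorem 2.** *For every $R\ge16$ there is a finite connected Cayley graph of degree $e^{O((\log R)^2\log\log R)}$ such that every $1$-Lipschitz map $f$ from it to any Hadamard space satisfies $\omega_f(R)\le170$.*

The disjoint union of these graphs embeds coarsely into no Hadamard space, so Theorem 2 contains the main theorem of [EMN]. The graphs used there to collapse the distance $R$ have degree $e^{\Theta(R^2)}$.

The closest earlier results are the following.

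1. Enflo's inequality [En] holds in Hadamard spaces (see [Oh]). Applied to Hamming cubes, it yields compression exponent at most $1/2$.
2. In [EMN], barycentric spaces are shown to have sharp metric cotype. The scaling parameter has since been determined for $L_1$ [CWX], the trace class [JLW], and nonnegative curvature [SZ].
3. Austin [Au] constructed amenable groups of compression exponent zero in $L_p$. In uniformly convex *Banach* spaces, groups can have arbitrarily poor compression [ADS], even if they are elementary amenable [OO]. The last two results rely on Lafforgue's expanders [La].
4. A recent preprint [OAI] constructs a hyperbolic group with no geometric action on a proper Hadamard space.

Section 2 explains why these approaches do not give Theorem 1.

### 1.1. Uniformly convex metric spaces

Fix $q\in[1,\infty)$ and write $A(x,y,z)=\frac12d(z,x)^q+\frac12d(z,y)^q$. Call $X$ *uniformly $q$-convex* if there are $\mathfrak m:X\times X\to X$ and $\delta:(0,1]\to(0,1]$ such that for all $x,y,z\in X$ and $\varepsilon\in(0,1]$, with $A=A(x,y,z)$,
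$$d(z,\mathfrak m(x,y))^q\le A,\qquad\text{and}\qquad d(x,y)^q\ge\varepsilon^qA\ \Longrightarrow\ d(z,\mathfrak m(x,y))^q\le(1-\delta(\varepsilon))A .$$
Call $X$ *uniformly convex* if this holds for some $q$. Compare [Ke]; we require no geodesics and impose no rate on $\delta$.

The class contains the $q$-barycentric spaces with constant $\beta$ of [MN, EMN]. These are the spaces in which each finitely supported probability measure $\mu$ has a point $\mathfrak B(\mu)$ with
$$\forall z\in X,\qquad d(\mathfrak B(\mu),z)^q+\beta^{-q}\int d(\mathfrak B(\mu),y)^q\,d\mu(y)\le\int d(z,y)^q\,d\mu(y). \tag{2}$$
The next theorem extends the non-universality of barycentric spaces proved in [EMN].

**Theorem 3.** *There is a locally finite metric space that embeds coarsely into no uniformly convex metric space.*

**Theorem 4.** *The group $\Gamma$ of Theorem 1 can be chosen so that the following also holds for every $1$-Lipschitz $f:\Gamma\to X$.*

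*(a) If $X$ is $q$-barycentric with constant $\beta$, then $\omega_f(t)\lesssim_{q,\beta}(\log t)^q\log\log t$ for $t\ge16$.*

*(b) If $X$ is uniformly convex, then $\omega_f(t)\le t^{o(1)}$ as $t\to\infty$.*

We use convexity in a linearized form. Say that $X$ has *gauge* $(q,\Lambda)$, where $\Lambda:(0,1]\to(0,\infty)$, if there is $\mathfrak m:X\times X\to X$ such that for all $x,y,z,\varepsilon$, with $A=A(x,y,z)$,
$$d(x,y)^q\le\varepsilon^qA+\Lambda(\varepsilon)\big(A-d(z,\mathfrak m(x,y))^q\big). \tag{3}$$
By (1), Hadamard spaces have gauge $(2,4)$. Section 4 checks that every uniformly convex space has a gauge, and that (2) gives the constant $\Lambda=(2\beta)^q$.

### 1.2. An inequality on free groups

Fix integers $M\ge2$ and $K\ge1$. Let $F$ be the free group with basis
$$a_1,\dots,a_M,\qquad u_{k,i}\quad(1\le k\le K,\ 1\le i\le M).$$
Put $a_{0,i}=a_i$, and for $1\le k\le K$ and $j\ne i$ define
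$$a_{k,i}=u_{k,i}\,a_{k-1,i},\qquad v_{k,i,j}=a_{k-1,j}^{-1}\,u_{k,i}\,a_{k-1,j}.$$
Let $V$ be the family of all the $v_{k,i,j}$. The set $S=\{a_1,\dots,a_M\}\cup V$ generates $F$, and $|S|\le KM^2$.

In the Cayley graph of $(F,S)$, left multiplication by $u_{k,i}$ moves each of the points $a_{k-1,1},\dots,a_{k-1,M}$ by one step, except for the $i$-th. The images of the exceptional points form the next configuration. This doubles the separation, but it barely changes the radius in a uniformly convex space.

For $g\in F$, let $\|g\|$ be the least number of letters $a_j^{\pm1}$ in a word over $S\cup S^{-1}$ that represents $g$. Letters from $V$ are not counted.

**Lemma 5.** *If $i\ne j$, then $\|a_{K,i}^{-1}a_{K,j}\|\ge2^{K+1}$.*

Suppose that $F$ acts by isometries on a metric space $Y$. Below, $\mathbb E$ with a subscript is a uniform average. For $y\in Y$ set
$$\alpha(y)=\max_jd(a_jy,y),\qquad \ell(y)=\big(\mathbb E_{v\in V}\,d(vy,y)^q\big)^{1/q},\qquad D(y)=\big(\mathbb E_{i\ne j}\,d(a_{K,i}y,a_{K,j}y)^q\big)^{1/q}.$$

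**Theorem 6.** *(a) If $Y$ is a Hadamard space, $q=2$ and $M\ge K+1$, then*
$$D(y)\le2e^2\big(\alpha(y)+K\ell(y)\big).$$

*(b) Suppose that $Y$ has gauge $(q,\Lambda)$. Fix $\varepsilon\in(0,1]$ and put $B=2+q\Lambda(\varepsilon)\varepsilon^{1-q}$. If $M\ge(4B/\varepsilon)^q$, then*
$$D(y)\le2(1+3\varepsilon)^K\big(\alpha(y)+KB\,\ell(y)\big).$$

The term $\ell(y)$ can be made small by moving the base point. The following lemma is a variant of the smoothing that underlies metric Markov cotype [Ba, MN].

**Lemma 7.** *Suppose that $Y$ has gauge $(q,\Lambda)$, and let $T\in\mathbb N$. Assume that $d(wy,y)\le1$ whenever $w$ is a product of at most $T$ elements of $V$. Then there is $y'\in Y$ with $d(y,y')\le3$ and*
$$\forall\eta\in(0,1],\qquad \ell(y')^q\le5\eta^q+\frac{4\Lambda(\eta)}T .$$

These three statements are proved in Section 3.

### 1.3. Non-embeddability

Let $\Sigma_T\subset F$ consist of the $a_j^{\pm1}$ and the products of at most $T$ elements of $V\cup V^{-1}$. By Lemma 5, the elements $b_{ij}=a_{K,i}^{-1}a_{K,j}$, $i\ne j$, have $\Sigma_T$-length at least $2^{K+1}$. This says that finitely many elements of $F$ are nontrivial. Free groups are residually finite, so the same length bound holds in some finite quotient $G=G(M,K,T)$ of $F$. Equip $G$ with the left-invariant word metric given by the image of $\Sigma_T$.

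For a metric space $X$, let $Y=X^G$ with the metric
$$d(\phi,\psi)=\big(\mathbb E_{h\in G}\,d(\phi(h),\psi(h))^q\big)^{1/q}.$$
The group $F$ acts isometrically on $Y$ by $(g\phi)(h)=\phi(hg)$. Averaging (3) over the coordinates shows that $Y$ inherits any gauge of $X$. Likewise, $Y$ is Hadamard if $X$ is and $q=2$. For $f\in Y$ we have $D(f)^q=\mathbb E_{i\ne j}\mathbb E_h\,d(f(h),f(hb_{ij}))^q$, so
$$\exists\,h\in G,\ i\ne j,\qquad d\big(f(h),f(hb_{ij})\big)\le D(f). \tag{4}$$

#### 1.3.1. Coarse embeddings

*Proof of Theorem 2.* Take $K=\lceil\log_2R\rceil$, $M=K+1$ and $T=K^2$. The degree of $G$ is at most
$$2M+\sum_{s=0}^T(2KM^2)^s=e^{O(K^2\log K)}.$$
If $f:G\to X$ is $1$-Lipschitz, then $\alpha(f)\le1$ and Lemma 7 applies to $y=f$. The point $y'$ that it provides satisfies
$$\alpha(y')\le7,\qquad D(f)\le D(y')+6. \tag{5}$$
Using $\Lambda=4$ and letting $\eta\to0$ gives $\ell(y')\le4/K$. By Theorem 6(a), $D(f)\le22e^2+6<170$. Now apply (4). ∎

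*Proof of Theorem 3.* Enumerate all the graphs $G(M,K,T)$ as $G_1,G_2,\dots$, and put $r_n=n+\operatorname{diam}G_n$. Let $Z$ be their disjoint union, where points of $G_n$ and $G_{n'}$, $n\neq n'$, are at distance $\max\{r_n,r_{n'}\}$. This space is locally finite.

Suppose that $f:Z\to X$ is a coarse embedding and that $X$ has gauge $(q,\Lambda)$. Rescaling $X$ preserves the gauge, so we may assume that $f$ is $1$-Lipschitz on each $G_n$.

Fix $K$. Take $\varepsilon=1/K$ and $M=\lceil(4B/\varepsilon)^q\rceil$. Choose $\eta$, and then $T$, so that $5\eta^q+4\Lambda(\eta)/T\le(KB)^{-q}$. Restrict $f$ to $G(M,K,T)$. Lemma 7, (5) and Theorem 6(b) give
$$D(f)\le2e^3(7+1)+6<330 .$$
By (4), $\omega_f(2^{K+1})\le330$ for every $K$, a contradiction. ∎

#### 1.3.2. Compression of groups

We place the finite examples inside one group, following the strategy of [ADS, OO]. We use this result of Olshanskii and Osin [OO, Theorem 1.1 and Corollary 1.2].

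> Let $H$ be an elementary amenable group. Let $L:H\to\mathbb N\cup\{0\}$ be symmetric and subadditive, and vanish only at the identity. Suppose that $|\{h:L(h)\le r\}|\le a^r$ for some $a$ and all $r\in\mathbb N$. Then $H$ is a subgroup of a finitely generated elementary amenable group $\Gamma$ whose word length satisfies $c|h|\le L(h)\le|h|$ for some $c>0$ and all $h\in H$.

*Proof of Theorems 1 and 4.* Let $H=\bigoplus G(M,K,1)$, where the sum is over $M\ge2$ and $1\le K\le M$. This group is locally finite, hence elementary amenable. Give each generator of $G(M,K,1)$ the weight $\lambda_M=\lceil7\log M\rceil$, and let $L$ be the resulting weighted word length.

Each summand has at most $2M^3$ nontrivial generators, inverses included. Hence the sum of $e^{-\text{weight}}$ over all generators is at most
$$\sum_{M\ge2}M\cdot2M^3\cdot M^{-7}<\tfrac12 .$$
Summing over words gives $\sum_{h\in H}e^{-L(h)}\le2$, so $|\{h:L(h)\le r\}|\le2e^r$. Let $\Gamma$ and $c$ be given by the quoted theorem.

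Let $f:\Gamma\to X$ be $1$-Lipschitz and $t\ge16$. Put $K=\lceil\log_2t\rceil$ and restrict $f$ to $G(M,K,1)$, where $M\ge K$ is chosen below. Then $\alpha(f),\ell(f)\le\lambda_M/c\lesssim\log M$, while $|b_{ij}|\ge L(b_{ij})\ge t$. By (4), $\omega_f(t)\le D(f)$.

If $X$ is Hadamard, take $M=K+1$. Theorem 6(a) gives $D(f)\lesssim K\log K$, which proves Theorem 1.

If $X$ satisfies (2), take $\varepsilon=1/K$ and $M=\lceil(4BK)^q\rceil$. Then $B\lesssim_{q,\beta}K^{q-1}$, and Theorem 6(b) gives $D(f)\lesssim_{q,\beta}K^q\log K$.

If $X$ is uniformly convex, fix $\varepsilon$ independently of $t$ and take $M=\max\{K,\lceil(4B/\varepsilon)^q\rceil\}$. Then
$$D(f)\lesssim_{X,\varepsilon}(1+3\varepsilon)^KK\log K\lesssim_\varepsilon t^{5\varepsilon}.$$
Since $\varepsilon$ is arbitrary, Theorem 4 follows. ∎

## 2. Earlier methods and remaining questions

### 2.1. Type and cotype

Hamming cubes cannot give an exponent below $1/2$, because the square root of their metric is Hilbertian.

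The cotype inequality of [EMN] concerns tori with $2^n$ generators, and it collapses distances of order $\sqrt n$. Replacing the vertices by trees, to bound the degree, stretches each edge by a factor of order $n$. Only a power-type bound survives. In Theorem 6, by contrast, $O(K^3)$ generators control the distance $2^K$.

On the other hand, our method does not recover the results of [EMN] on embeddings of $\ell_p$.

### 2.2. Expanders and group actions

Some expanders embed into Hadamard spaces with bounded distortion [Ko], and we know of no expander with respect to all Hadamard spaces. So the arguments of [ADS, OO] lack the input they would need here.

The obstruction of [OAI] concerns actions. It does not restrict embeddings of the group, since every hyperbolic group embeds quasi-isometrically into a real hyperbolic space [BS].

### 2.3. Bounded geometry

The natural goal is the following question of [EMN], which we leave open.

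**Question 8.** Is there a metric space of bounded geometry that embeds coarsely into no Hadamard space?

Our group $\Gamma$ is not an example, because amenable groups embed coarsely into Hilbert space [BCV]. Theorem 1 bounds the degree and lets the compression grow slowly. Theorem 2 bounds the compression and lets the degree grow. We cannot bound both.

Both losses originate in Lemma 10(a) below, which cannot be improved. Let $x_1,\dots,x_M$ be a regular Euclidean simplex with center $0$ and circumradius $\rho$. Let $u_i$ be the reflection in the hyperplane parallel to the facet opposite $x_i$, at distance $\ell/2$ outside it. Then $u_i$ moves the other vertices by $\ell$, and $u_ix_i$ is the negative multiple of $x_i$ of norm $\frac{M+1}{M-1}\rho+\ell$. So equality holds in that lemma.

**Question 9.** Is there a finitely generated group whose Lipschitz maps into Hadamard spaces all have compression $o(\log t)$?

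## 3. Proof of Theorem 6 and the two lemmas

### 3.1. Lengths

*Proof of Lemma 5.* Let $F_k$ be generated by the $a_j$ and by the $u_{l,i}$ with $l\le k$. Let $S_k$ consist of the $a_j$ and the $v_{l,i,j}$ with $l\le k$. The retraction $F\to F_k$ that kills the other basis elements fixes $S_k$ and kills the rest of $S$. Therefore, for $g\in F_k$, the value $\|g\|$ can be computed using words over $S_k\cup S_k^{-1}$.

We show by induction that $\|a_{k,i}^{-1}a_{k,j}\|\ge2^{k+1}$ for $i\ne j$. The case $k=0$ holds because $S_0$ is a basis of $F_0$.

Let $k\ge1$, and let $W_i\subset F_k$ be the set of reduced words in the basis that begin with $u_{k,i}$. These sets are disjoint, and $a_{k,i}\in W_i$. The only edge of the Cayley tree of $F_k$ that leaves $W_i$ is $\{1,u_{k,i}\}$. In particular, right multiplication by $F_{k-1}$ preserves $W_i$ and its complement.

Now consider the Cayley graph of $(F_k,S_k)$. Edges labeled by $S_{k-1}$ do not leave $W_i$. Every other edge has the form
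$$\{g\,a_{k-1,s},\ g\,u_{k,r}\,a_{k-1,s}\},\qquad s\ne r .$$
It has exactly one endpoint in $W_i$ only if $g=1$ and $r=i$. That endpoint is then $u_{k,i}a_{k-1,s}$, with $s\ne i$.

Take a path from $a_{k,i}$ to $a_{k,j}$. Its maximal initial segment inside $W_i$ runs from $u_{k,i}a_{k-1,i}$ to $u_{k,i}a_{k-1,s}$ for some $s\ne i$. This segment spells $a_{k-1,i}^{-1}a_{k-1,s}$, so by induction it contains at least $2^k$ counted letters. The same holds for the maximal final segment inside $W_j$. The two segments are disjoint, which completes the induction. ∎

### 3.2. Radii

For $x_1,\dots,x_M\in Y$ put
$$\operatorname{rad}(x_1,\dots,x_M)=\inf_{p\in Y}\big(\mathbb E_j\,d(p,x_j)^q\big)^{1/q}.$$
The next lemma rests on the fact that a minimizer is insensitive to replacing one of the points. This is the idea known in learning theory as stability [BE].

We use two facts about a Hadamard space, for $q=2$ [St, Proposition 4.3 and Theorem 6.3]. The infimum above is attained at a unique point, the barycenter. The barycenters $p,p'$ of $(x_j)$ and $(x_j')$ satisfy $d(p,p')\le\mathbb E_j\,d(x_j,x_j')$.

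For a space with gauge $(q,\Lambda)$ we use the following substitute. Let $z$ be a finitely supported random point of $Y$, let $\Phi(p)=\mathbb E\,d(p,z)^q$, and let $\varphi=\inf\Phi$. Taking expectations in (3) gives, for all $p,p'\in Y$ and $\varepsilon\in(0,1]$,
$$d(p,p')^q\le\varepsilon^q\bar A+\Lambda(\varepsilon)(\bar A-\varphi),\qquad\text{where}\quad\bar A=\tfrac12\Phi(p)+\tfrac12\Phi(p'). \tag{6}$$

**Lemma 10.** *Let $x_1,\dots,x_M\in Y$ and let $u_1,\dots,u_M$ be isometries of $Y$. Put*
$$\rho=\operatorname{rad}(x_1,\dots,x_M),\qquad\rho'=\operatorname{rad}(u_1x_1,\dots,u_Mx_M),\qquad\ell^q=\mathbb E_{i\ne j}\,d(u_ix_j,x_j)^q .$$

*(a) If $Y$ is Hadamard and $q=2$, then $\rho'\le\frac{M+1}{M-1}\rho+\ell$.*

*(b) If $Y$ has gauge $(q,\Lambda)$ and $\varepsilon,B$ are as in Theorem 6(b), then $\rho'\le(1+2\varepsilon+4BM^{-1/q})\rho+B\ell$.*

*Proof.* Let $\ell_i^q$ be the average of $d(u_ix_j,x_j)^q$ over $j\ne i$, so that $\mathbb E_i\ell_i^q=\ell^q$. For every $p\in Y$,
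$$d(u_ix_i,p)\le d(x_i,p)+d(u_ip,p). \tag{7}$$

(a) Let $p$ be the barycenter of $(x_j)_j$. Then $u_ip$ is the barycenter of $(u_ix_j)_j$, so
$$M\,d(u_ip,p)\le(M-1)\ell_i+d(u_ix_i,x_i)\le(M-1)\ell_i+2d(x_i,p)+d(u_ip,p).$$
Thus $d(u_ip,p)\le\ell_i+\frac2{M-1}d(x_i,p)$. Substitute this into (7) and take the $L_2$ average over $i$.

(b) Write $N(p)=(\mathbb E_j\,d(p,x_j)^q)^{1/q}$. We first claim that
$$N(p),N(p')\le r\quad\Longrightarrow\quad d(p,p')\le2\varepsilon\rho+B(r-\rho). \tag{8}$$
Put $E=(B-2)(r-\rho)$. By (6) and the bound $r^q-\rho^q\le qr^{q-1}(r-\rho)$,
$$d(p,p')^q\le(\varepsilon r)^q+(\varepsilon r)^{q-1}E\le2(\varepsilon r)^q+E^q\le(2\varepsilon r+E)^q .$$
Since $\varepsilon\le1$, this gives (8).

Fix $p\in Y$ and put $r_0=N(p)$. For $j\ne i$ we have
$$d(u_ip,x_j)\le d(p,x_j)+d(u_ix_j,x_j). \tag{9}$$
Hence $d(u_ip,p)\le2d(p,x_j)+d(u_ix_j,x_j)$. Averaging over $j\ne i$ and using $M/(M-1)\le2$ gives $d(u_ip,p)\le4r_0+\ell_i$. Therefore
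$$d(u_ip,x_i)\le d(p,x_i)+\ell_i+4r_0. \tag{10}$$
By (9), (10) and Minkowski's inequality,
$$N(u_ip)\le r_0+\ell_i+4r_0M^{-1/q}.$$
Apply (8) to $p$ and $u_ip$, and substitute the result into (7):
$$d(u_ix_i,p)\le d(x_i,p)+2\varepsilon\rho+B\big(r_0-\rho+\ell_i+4r_0M^{-1/q}\big).$$
Take the $L_q$ average over $i$, and let $r_0$ tend to $\rho$. ∎

*Proof of Theorem 6.* Put
$$\rho_k=\operatorname{rad}(a_{k,1}y,\dots,a_{k,M}y),\qquad\ell_{(k)}^q=\mathbb E_{i\ne j}\,d(v_{k,i,j}y,y)^q .$$
Taking $p=y$ shows that $\rho_0\le\alpha(y)$. The triangle inequality gives $D(y)\le2\rho_K$, and Hölder's inequality gives $\sum_k\ell_{(k)}\le K\ell(y)$.

Apply Lemma 10 with $x_j=a_{k-1,j}y$ and $u_i=u_{k,i}$. Then $u_ix_i=a_{k,i}y$, and $d(u_ix_j,x_j)=d(v_{k,i,j}y,y)$ for $j\ne i$. Under the respective hypotheses on $M$ we obtain
$$\rho_k\le\Big(1+\frac2K\Big)\rho_{k-1}+\ell_{(k)}\quad\text{in case (a)},\qquad\rho_k\le(1+3\varepsilon)\rho_{k-1}+B\ell_{(k)}\quad\text{in case (b)}.$$
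Iterating these inequalities proves the theorem. ∎

### 3.3. Moving the base point

*Proof of Lemma 7.* Let $\xi$ be the identity with probability $1/2$, and otherwise a uniformly random member of $V$. Let $\xi_1,\dots,\xi_T$ be independent copies of $\xi$. For $0\le s\le T$ put
$$\Phi_s(p)=\mathbb E\,d(p,\xi_1\cdots\xi_sy)^q,\qquad\varphi_s=\inf\Phi_s .$$
By assumption $0\le\varphi_s\le\Phi_s(y)\le1$. So there is $s<T$ with $\varphi_{s+1}-\varphi_s\le1/T$. Choose $y'$ with $\Phi_{s+1}(y')\le\varphi_{s+1}+1/T\le2$. The triangle inequality in $L_q$ gives $d(y',y)\le2^{1/q}+1\le3$.

Since $\Phi_{s+1}(y')=\mathbb E\,\Phi_s(\xi^{-1}y')$, we have
$$\mathbb E_{v\in V}\Big[\tfrac12\Phi_s(y')+\tfrac12\Phi_s(v^{-1}y')\Big]=\Phi_{s+1}(y')\le\varphi_s+\frac2T\le3 .$$
Apply (6) with $\Phi=\Phi_s$, $p=y'$, $p'=v^{-1}y'$ and $\varepsilon=\eta$, and average over $v\in V$. As $d(v^{-1}y',y')=d(vy',y')$, we get $\ell(y')^q\le3\eta^q+2\Lambda(\eta)/T$, which implies the stated bound. ∎

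## 4. Remarks on the convexity condition

A uniformly $q$-convex space has gauge $(q,2^q/\delta)$. If $d(x,y)^q<\varepsilon^qA$, then (3) holds because its last term is nonnegative. Otherwise, since $d(x,y)^q\le2^qA$,
$$A-d(z,\mathfrak m(x,y))^q\ge\delta(\varepsilon)A\ge2^{-q}\delta(\varepsilon)\,d(x,y)^q .$$

Suppose next that $X$ satisfies (2). Let $m=\mathfrak m(x,y)$ be $\mathfrak B(\mu)$ for the uniform measure $\mu$ on $x,y$. Since $\frac12d(m,x)^q+\frac12d(m,y)^q\ge2^{-q}d(x,y)^q$, inequality (2) gives
$$A-d(z,m)^q\ge(2\beta)^{-q}d(x,y)^q .$$
So $X$ is uniformly $q$-convex and has the constant gauge $\Lambda=(2\beta)^q$. Only barycenters of pairs of points are needed for Theorems 3 and 4.

## References

[ADS] G. Arzhantseva, C. Druţu, M. Sapir, *Compression functions of uniform embeddings of groups into Hilbert and Banach spaces*, J. Reine Angew. Math. 633 (2009).

[Au] T. Austin, *Amenable groups with very poor compression into Lebesgue spaces*, Duke Math. J. 159 (2011).

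[Ba] K. Ball, *Markov chains, Riesz transforms and Lipschitz maps*, Geom. Funct. Anal. 2 (1992).

[BCV] M. Bekka, P.-A. Cherix, A. Valette, *Proper affine isometric actions of amenable groups*, London Math. Soc. Lecture Note Ser. 227 (1995).

[BE] O. Bousquet, A. Elisseeff, *Stability and generalization*, J. Mach. Learn. Res. 2 (2002).

[BS] M. Bonk, O. Schramm, *Embeddings of Gromov hyperbolic spaces*, Geom. Funct. Anal. 10 (2000).

[CWX] Q. Cheng, Y. Wang, B. Xiang, *Sharp metric cotype inequalities for $L_1$ via nonlinear cut smoothing*, arXiv:2609.08749.

[EMN] A. Eskenazis, M. Mendel, A. Naor, *Nonpositive curvature is not coarsely universal*, Invent. Math. 217 (2019).

[En] P. Enflo, *On the nonexistence of uniform homeomorphisms between $L_p$-spaces*, Ark. Mat. 8 (1969).

[Gr] M. Gromov, *Asymptotic invariants of infinite groups*, London Math. Soc. Lecture Note Ser. 182 (1993).

[JLW] Y. Jiao, S. Luo, L. Wu, *The sharp scale inequality for the Schatten trace class*, arXiv:2610.21445.

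[Ke] M. Kell, *Uniformly convex metric spaces*, arXiv:1406.3215.

[Ko] T. Kondo, *CAT(0) spaces and expanders*, Math. Z. 271 (2012).

[La] V. Lafforgue, *Un renforcement de la propriété (T)*, Duke Math. J. 143 (2008).

[MN] M. Mendel, A. Naor, *Spectral calculus and Lipschitz extension for barycentric metric spaces*, Anal. Geom. Metr. Spaces 1 (2013).

[OAI] OpenAI, *A hyperbolic group with no geometric CAT(0) action*, preprint (2026), github.com/openai/math.

[Oh] S. Ohta, *Markov type of Alexandrov spaces of non-negative curvature*, Mathematika 55 (2009).

[OO] A. Yu. Olshanskii, D. V. Osin, *A quasi-isometric embedding theorem for groups*, Duke Math. J. 162 (2013); arXiv:1202.6437.

[St] K.-T. Sturm, *Probability measures on metric spaces of nonpositive curvature*, Contemp. Math. 338 (2003).

[SZ] L. Sun, Y. Zhang, *The linear scale in metric cotype for Alexandrov spaces of nonnegative curvature*, arXiv:2609.08754.
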